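\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\def\eps{\varepsilon}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\av#1{\left\langle #1\right\rangle}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\def\head#1{\vskip 0.3 cm\noindent{\bf #1}}
\def\qed{\hfill $\square$\vskip 0.3 cm}

\title{Diffusion by close encounters in the spatial restricted three--body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We derive the statistical theory of close encounters, due to \"Opik, from the equations of the spatial circular restricted three-body problem. Let $\mu$ be the mass of the planet and $3-U^2$ the Jacobi constant, with $\mu^{1/3}\ll U\le \mu^{1/3-\gamma}$. For any absolutely continuous distribution of exterior planet-crossing initial data, the direction of the encounter velocity converges, as $\mu\to0$, to a time-changed Brownian motion on the sphere. The time scale is $U^5/(\mu^2\log (U^3/\mu))$, and the convergence holds until the exit from a domain which avoids three great circles. The diffusion coefficient and the probability of an impact are explicit. The only randomness is in the initial condition, and the Newtonian potential is not truncated.
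\end{abstract}

\section{Introduction}

\noindent
{\bf A.} {\it Motivations.} One passage of a comet near a planet can be computed with any precision: after the work of Levi-Civita in the plane, Cardin and Guzzo \cite{CG} integrated it in space by a convergent series. The orbit of a comet, however, is shaped by a long chain of encounters, and each of them amplifies the uncertainty on the next one. Since \"Opik \cite{O51,O76}, such chains have been treated statistically. Every encounter turns the planetocentric velocity by Rutherford's angle, and successive impact parameters are {\it assumed} to be independent and uniformly distributed. The direction of the velocity then performs a random walk on a sphere. This assumption underlies the Monte Carlo models of the transport of small bodies \cite{Ar} and the kinetic theory of planetesimals \cite{Ida}.

The introduction of \cite{CG} lists the justification of \"Opik's theory among the open questions of the subject. The statistical part of that theory is a hypothesis of molecular chaos for a reversible system with three degrees of freedom and a single scatterer. In this paper we prove it, in a range of Jacobi constants close to $3$, and we identify the limit process.

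The primaries $P_1,P_2$ have masses $1-\mu,\mu$, unit distance and unit angular velocity. In the rotating frame, let $q\in\RR^3$ be the position of the massless body $P$ relative to $P_1$, so that $P_2$ is at $e_1=(1,0,0)$, and let ${\bf p}$ be the barycentric momentum. The Hamiltonian is
\begin{equation}\label{ham}
h={|{\bf p}|^2\over2}-(q_1{\bf p}_2-q_2{\bf p}_1)+\mu\,{\bf p}_2-{1-\mu\over|q|}-{\mu\over|q-e_1|} .
\end{equation}

\head{B.} {\it Statement of the main result.} We fix the energy $h=-{3\over2}+{1\over2}U^2$. To leading order, $U$ is the relative speed at an encounter. We set
$$
\eps={\mu\over U^3},\qquad \ell=\log{1\over\eps} .
$$
Thus $\eps$ is the ratio between the impact parameter $\mu/U^2$ of a strong deflection and the size $U$ of the epicycle of $P$, and $\ell$ is the Coulomb logarithm.

Let $L,G,H,{\sf l},{\sf g},{\sf h}$ be the Delaunay variables of $|{\bf p}|^2/2-1/|q|$, the node ${\sf h}$ being measured from $P_2$. Define $p,y\in\RR$ and $w=(w_1,w_2)\in\CC^2$ by
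\begin{equation}\label{vars}
\begin{array}{ll}
H=1+Up, & \quad Uw_1=\sqrt{2(L-G)}\,e^{i{\sf l}},\\[2pt]
{\sf l}+{\sf g}+{\sf h}=Uy, & \quad Uw_2=\sqrt{2(G-H)}\,e^{i({\sf l}+{\sf g})} .
\end{array}
\end{equation}
Approximately, the semi-major axis is $1+2Up$, the eccentricity is $U|w_1|$ and the inclination is $U|w_2|$. We consider exterior orbits, $p>0$, and we observe them at the {\it oppositions} $Uy=\pi$ mod $2\pi$. In the energy level the oppositions form a section $\Sigma$, on which $w$ is a coordinate and the Liouville measure is the Lebesgue measure. Put
$$
J={|w|^2\over2},\qquad p(J)=\sqrt{2J-1\over3},\qquad A={w_2-w_1\over2},\qquad B=-{\bar w_1+\bar w_2\over2} .
$$
Let $\lambda$ be a root of largest modulus of $\lambda^2-2p(J)\lambda+AB=0$, and define
\begin{equation}\label{defV}
\begin{gathered}
m=\max(|A|,|B|,|\lambda|),\\
V_2=p(J),\qquad V_3={m^2-J/2\over p(J)},\qquad V_1=\sqrt{1-V_2^2-V_3^2} .
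\end{gathered}
\end{equation}
Let ${\cal O}=\{v\in{\mathbb S}^2: v_1,v_2,v_3>0\}$. Proposition 1 below gives the meaning of these formulas. Up to a null set, $V^{-1}({\cal O})$ consists of the orbits which the secular motion brings to intersect the orbit of $P_2$. The vector $V$ is constant in the secular motion. At an intersection, its entries are the absolute values of the radial, tangential and vertical components of the unit relative velocity.

For $v\in{\cal O}$, let ${\cal A}(v)$ be the area of the set $\{V_2=v_2,\ V_3\le v_3\}$ in the coordinates $(|A|^2,\arg AB)$; it is given by the quadrature (\ref{area}). Regarding ${\cal A}$ as a function of $(v_2,v_3)$, we define the positive analytic function
\begin{equation}\label{defD}
{\cal D}(v)={2\over \pi\, v_1\,\partial{\cal A}/\partial v_3} .
\end{equation}
We denote by $\Delta$ the Laplacian of the unit sphere.

\head{Theorem 1.} {\it Let $\Omega$ be a domain with smooth boundary and with closure contained in ${\cal O}$. There exists $\gamma>0$ with the following property. Let $\mu\to0$, and let $U=U(\mu)$ satisfy
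\begin{equation}\label{window}
U\mu^{-1/3}\to\infty,\qquad U\le\mu^{1/3-\gamma} .
\end{equation}
Choose the initial condition $w\in\Sigma$ according to any fixed probability density $f_0$ vanishing outside $V^{-1}(\Omega)$. Let $V^\mu_t$ be the value of $V$ at the last opposition up to the time
$$
{U^5\over\mu^2\,\ell}\;t ,
$$
stopped at the first opposition at which $V\notin\Omega$, and let $\tau^\mu$ be the corresponding value of $t$. Then $V^\mu$ converges in law, in the Skorokhod space, to the diffusion $V_t$ with generator
$$
{\cal D}(v)\,\Delta
$$
and initial law $V_*(f_0\,dw)$, stopped at its exit time $\tau$ from $\Omega$.}
\vskip 0.3 cm

It is part of the statement that, on every bounded interval of $t$, these oppositions exist with probability tending to one. Since the limit is a time-changed Brownian motion, we obtain:

\head{Corollary.} {\it In the limit (\ref{window}), the probability that $V$ leaves $\Omega$ tends to one, and the law of the exit point converges to the harmonic measure of $\Omega\subset{\mathbb S}^2$.}

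\begin{itemize}
\item[ ] {\bf Remark.} The process is not followed up to the boundary of ${\cal O}$, which corresponds to tangent ($v_1=0$), co-orbital ($v_2=0$) and planar ($v_3=0$) orbits. The exponent $\gamma$ is not explicit. Speeds $U$ of order one are not covered: the mechanism of the proof requires $\mu/U^4$ to be large.
\end{itemize}

\noindent
{\bf C.} {\it On the proof of Theorem 1.} The return map to $\Sigma$ is the composition of a scattering map, close to that of Hill's problem, with a twist of size $1/U$. The twist renews the phase of $P$ from one conjunction to the next. This fails near the critical points of the energy exchange and at the strongest deflections, and the conservation of volume shows that both are avoided with high probability.

The renewal of one phase is not yet \"Opik's hypothesis. The impact parameter has two components, and only one of them is controlled by the phase. The other is the distance between the two orbits, which evolves deterministically under a non-smooth secular Hamiltonian. We compute this Hamiltonian by Jensen's formula. It turns out that the four orbit crossings of a secular cycle have the same encounter velocity, up to signs; this is the reason why the limit lives on the sphere. Finally, we average over the secular cycle a generator which is singular at the crossings. Its singular part is isotropic and produces the factor $\ell$, and all the other second order terms are negligible in comparison.

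\head{D.} {\it The probability of an impact.} The same proof gives the law of the closest approach to the planet.

\head{Theorem 2.} {\it Under the assumptions of Theorem 1, fix $t,\varrho>0$. Let ${\cal I}_\mu$ be the event that the distance of $P$ from $P_2$ stays larger than $\varrho\,\mu\sqrt\ell/U^2$ up to the rescaled time $\min(t,\tau^\mu)$. Then, for every bounded continuous functional $\Upsilon$ of the path,
$$
\EE\left[\Upsilon(V^\mu)\,1_{{\cal I}_\mu}\right]\longrightarrow
\EE\left[\Upsilon(V)\exp\left(-{\varrho^2\over2}\int_0^{\min(t,\tau)}{\cal D}(V_s)\,ds\right)\right] .
$$}

In the original units, a planet of radius ${\sf R}=\varrho\mu\sqrt\ell/U^2$ is therefore hit at the rate ${\sf R}^2{\cal D}/(2U)$. \"Opik assumed that the pericentre precesses uniformly at constant eccentricity and inclination. This would give ${\cal A}=\pi v_3^2$, and hence his probability per revolution ${\sf R}^2/(\pi Uv_1v_3)$ \cite{O51}. Formula (\ref{defD}) replaces that assumption by the true secular motion.

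\head{E.} {\it Earlier work.} Infinite chains of close encounters were constructed in \cite{FNS,BM}, and collision orbits were shown to be asymptotically dense in the planar problem in \cite{GKZ}. These results concern sets of measure zero. Diffusion processes were found in the planar elliptic restricted problem, for realistic masses, by Capi\'nski and Gidea \cite{CaG} and by Guardia, Kaloshin, Mart\'\i n and Rold\'an \cite{GKMR}. There the initial measures are specially constructed and are singular with respect to the Lebesgue measure. To our knowledge, Theorem 1 is the first diffusion limit in the three-body problem for Lebesgue-typical initial data. The limit is of Landau type. Equations of this type have been derived for many scatterers with random positions, see \cite{DGL} and, for a truncated Coulomb potential, \cite{LB}.

Several ingredients are known. The description of conjunctions by Hill's problem is due to H\'enon and Petit \cite{HP}, and the combination of a kick and a twist is the encounter map of \cite{DQT}. The Coulomb logarithm goes back to Landau and Chandrasekhar, and appears for planetesimals in \cite{Ida}. The secular potential of Hill's problem was studied by Namouni \cite{Na}, and the continuation of secular motions through orbit crossings by Gronchi and Milani \cite{GM}. Section 5 is a version of Dolgopyat's method of standard pairs \cite{Do}, which was applied to a standard map with a large parameter in \cite{BDZ}. Section 6 uses the perturbed test functions of \cite{PSV}.

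\vskip 0.3 cm
The paper is organized as follows. Section 2 describes the secular motion. Sections 3 and 4 describe the return map, far from $P_2$ and near $P_2$. In Section 5 we prove that the phase is renewed, and in Section 6 we compute the mean effect of the encounters. The theorems are proved in Section 7. The Appendix states two classical tools.

\section{The scaled Hamiltonian and the secular motion}

We fix domains $\Omega\Subset\Omega_1\Subset\Omega_2\Subset{\cal O}$. All the initial points considered below satisfy $V\in\overline{\Omega}_2$, and their images stay in a fixed compact subset of $V^{-1}({\cal O})$. Constants may depend on these sets and on the test functions, but not on $\eps,U$.

\head{The scaling.} Put $r=(q-e_1)/U$, $P=({\bf p}-e_2)/U$ and $K=(h+3/2)/U^2$. Both $(r,P)$ and $(y,p,w)$ are canonical variables for $K$, with the original time. From (\ref{ham}),
\begin{equation}\label{K}
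K=K_0-{\eps\over|r|}+\eps Uh_1,\qquad h_1={\bf p}_2+{1\over|q|},
\end{equation}
\begin{align*}
K_0&={|P|^2\over2}-(r_1P_2-r_2P_1)+{1-Ur_1-|e_1+Ur|^{-1}\over U^2}\\
&=J-{3\over2}p^2+O(U).
\end{align*}
The Keplerian part $K_0$ depends only on $p,J,U$. Moreover $q={\rm Rot}_{Uy}Q$, where ${\rm Rot}$ is the rotation about the third axis and
$$
Q=e_1+U\,(2p-\re w_1,\ 2\im w_1,\ \im w_2)+O(U^2)
$$
is an analytic function of $(Up,Uw)$. We work on the level $K=1/2$ and treat $\eps,U$ as independent parameters. For bounded $y$ everything is analytic at $U=0$, where $K$ is the Hamiltonian of Hill's problem.

We call {\it free orbits} the orbits for $\eps=0$, and we label them by the value of $w$ at $y=0$. For $U=0$ they are
$$
r(t;w)=\left(2p-\re(e^{it}w_1),\ -3pt+2\im(e^{it}w_1),\ \im(e^{it}w_2)\right),\qquad p=p(J).
$$
Let ${\cal C}$ be the set of the $w$ for which this orbit passes through $r=0$. Outside ${\cal C}$ we define the real analytic function
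$$
W(w)=\int_{\RR}\left({1\over|r(t;w)|}-{1\over\sqrt{1+9p^2t^2}}\right)dt .
$$

\head{The reduced space.} The rotations $w\mapsto e^{i\theta}w$ form the flow of $J$, and we denote by $\av{\cdot}$ the average over them. We use the coordinates
$$
\theta=\arg A,\qquad x=(J,a,\vartheta)=(J,|A|^2,\arg AB),
$$
and we call $x$ the reduced point. We will see that $AB\ne0$ on $V^{-1}({\cal O})$. The map $w\mapsto\sqrt2(A,\bar B)$ is unitary. Hence $|A|^2+|B|^2=J$, the volume is $d\theta\,dx$, and $(a,\vartheta)$ are canonical on the reduced level sets of $J$. The {\it secular flow} is the Hamiltonian flow of $-\av W$ on these level sets, and $\bar Z$ denotes its vector field.

\head{Proposition 1.} {\it (i) We have $\av W=-{2\over3p}\log m$.

(ii) Let $v\in{\cal O}$, $p=v_2$, $J=(1+3p^2)/2$ and $m^2=J/2+pv_3$. In the reduced space, the set $\{V=v\}$ is the boundary of the curvilinear rectangle
$$
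J-m^2\le a\le m^2,\qquad|\vartheta|\le\vartheta_*(a),
$$
where $\vartheta_*\in(0,\pi)$ is defined, with $m'=\sqrt{a(J-a)}/m$, by
$$
mm'\cos\vartheta_*={m^2+m'^2\over2}-{(m^2-m'^2)^2\over8p^2} .
$$
It is a periodic orbit of the secular flow. Its enclosed area and its period are
\begin{equation}\label{area}
{\cal A}=2\int_{J-m^2}^{m^2}\vartheta_*(a)\,da,\qquad T=3m^2\,{\partial{\cal A}\over\partial v_3} .
\end{equation}

(iii) As $v$ varies, the four corners describe smooth surfaces $\Gamma_1,\dots,\Gamma_4$, transverse to the secular flow on both sides. The circle over a corner contains exactly one point of ${\cal C}$, and the other circles contain none. The corresponding free orbit meets $r=0$ once, with velocity $(\pm v_1,v_2,\pm v_3)$, the four choices of signs corresponding to the four corners.}

\head{Proof of Proposition 1.} Along a free orbit,
$$
\zeta(t):=r_1+ir_3=2p+Ae^{it}+Be^{-it},\qquad r(t;e^{i\theta}w)=r(t+\theta;w)+3p\,\theta\,e_2 .
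$$
So the average over $\theta$ spreads the orbit uniformly in the direction $e_2$. Integrating first in this direction, we get
$$
\av W=-{2\over3p}\,{1\over2\pi}\int_0^{2\pi}\log|\zeta(t)|\,dt .
$$
The polynomial $AX^2+2pX+B$ has the roots $-\lambda/A$ and $-(2p-\lambda)/A$, and $|\lambda||2p-\lambda|=|A||B|$. Jensen's formula then gives (i).

For (ii), note that
$$
4m^2=(2p+v_3)^2+v_1^2,\qquad 4(J-m^2)=(2p-v_3)^2+v_1^2>0 .
$$
The conditions $|A|,|B|\le m$ mean $J-m^2\le a\le m^2$; in particular $AB\neq0$. For such $a$ we have $\sqrt{J-m^2}\le m'\le J/(2m)<m$. The non-real number $\lambda_0=(2p+v_3+iv_1)/2$ has $|\lambda_0|=m$ and $|2p-\lambda_0|=\sqrt{J-m^2}$. Hence $|2p-m|<m'<2p+m$, and there is exactly one pair of non-real conjugate numbers $\lambda$ with $|\lambda|=m$, $|2p-\lambda|=m'$. They satisfy $\re\lambda>p$, so $\lambda(2p-\lambda)$ is not real. Computing its real part, we find that its argument is $\pm\vartheta_*$.

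At fixed $J$ and $a$,
\begin{equation}\label{mono}
\partial_\vartheta\log|\lambda|=-{p\,\im\lambda\over2|p-\lambda|^2},
\end{equation}
and for $\sin\vartheta\ne0$ this is non-zero and has the sign of $\sin\vartheta$. Therefore $|\lambda|\le m$ if and only if $|\vartheta|\le\vartheta_*(a)$. On each side of the rectangle one of $|A|,|B|,|\lambda|$ realizes the maximum, and it is analytic with non-zero differential. By (\ref{mono}) the sides meet transversally, which also gives the transversality in (iii). The period is the derivative of the area with respect to the energy. Since $\partial\av W/\partial v_3=-1/(3m^2)$, we obtain (\ref{area}).

The function $\zeta$ has a real zero if and only if $|\lambda|$ equals $|A|$ or $|B|$. Since $|\lambda|^2\geq|A||B|$ and $m^2>J/2$, this happens exactly at the corners. There $|A|\ne|B|$, so the zero is unique modulo $2\pi$. Hence exactly one $\theta$ modulo $2\pi$ gives a collision, and it does so at exactly one time.

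Finally, a free orbit passing through $r=0$ with unit velocity $v$ has at that instant $p=v_2$, $w_1=2p+iv_1$ and $w_2=v_3$. Then $A+B=-2p$, so the two roots $\lambda$, $2p-\lambda$ are $-A$ and $-B$. Moreover
$$
|A|^2={J\over2}-pv_3,\qquad|B|^2={J\over2}+pv_3,\qquad\im AB={v_1v_3\over2} .
$$
Thus $V=(|v_1|,v_2,|v_3|)$, and the signs of $v_1,v_3$ select the corner. \qed

We call a function of $x$ {\it piecewise smooth} if it is continuous, and smooth up to the boundary on each of the four regions cut out by the $\Gamma_j$. The function $V$ is an example.

\head{Coordinates near the collisions.} Near $\{r=0,\ |P|=1\}$ we have $K_0=|P|^2/2+O(|r|)$, and the free flow is transverse to the hypersurface $r\cdot P=0$. Let $s$ be the time elapsed since the crossing of this hypersurface, let $E=K_0$, and let
$$
v=P/|P|,\qquad b=|P|\,r\in v^\perp
$$
be evaluated at the crossing. There $r\cdot dP=b\cdot dv$. Hence $(s,E)$ and $(b,v)\in T^*{\mathbb S}^2$ are canonical coordinates, analytic also in $U$, and
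\begin{equation}\label{box}
r={b\over\sqrt{2E}}+s\sqrt{2E}\,v+O(s^2+|b|^2).
\end{equation}
We use them for $|s|\le s_0$, with $s_0$ small. The free orbits passing near the origin are labelled both by $w$ and by $(b,v)$, and the change of label is symplectic. For $U=0$ we have ${\cal C}=\{b=0\}$. With this value of $U$ and a small constant $\beta_0$, we put $\beta(w)=|b|$ if $|b|\le\beta_0$, and $\beta(w)=\beta_0$ elsewhere.

\head{Lemma 1.} {\it There are disjoint neighbourhoods ${\cal N}_j=\{|d|<d_0\}$ of the $\Gamma_j$, a piecewise smooth function $d$ on them, and smooth positive functions $c_j(V),\omega_j(V)$, such that $\Gamma_j=\{d=0\}$ and
\begin{equation}\label{cj}
\bar Zd=\omega_j,\qquad c_j\,\omega_j=V_1V_2/m^2 .
\end{equation}
On the circle over $x\in{\cal N}_j$, near ${\cal C}$, and in a suitable orthonormal basis,
$$
b=(d,z)+O(d^2+z^2),\qquad v=(\pm V_1,V_2,\pm V_3)+O(|d|+|z|),
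$$
where $z$ is an affine function of $\theta$ with slope $c_j$.}

\head{Proof of Lemma 1.} Let $\varphi$ be the signed secular time from $\Gamma_j$, and measure $\theta$ from its collision value, which is a smooth function of $V$. On each side of $\Gamma_j$, $(V,\varphi,\theta)$ are smooth coordinates, and
$$
b=\varphi\,b_\varphi+\theta\,b_\theta+O(\varphi^2+\theta^2),
$$
with the same $b_\theta$ on both sides. Let $dS$ be the area element of ${\mathbb S}^2$. The volume equals both $dJ\,d\av W\,d\varphi\,d\theta$ and $d^2b\,dS$. Therefore
$$
|b_\varphi\wedge b_\theta|={dJ\,d\av W\over dS}={3V_2\,dV_2\;dV_3/(3m^2)\over dV_2\,dV_3/V_1}={V_1V_2\over m^2} .
$$
Take $c_j=|b_\theta|$, define $\omega_j$ by (\ref{cj}), put $d=\omega_j\varphi$, and direct the second basis vector along $b_\theta$. \qed

Outside the ${\cal N}_j$ we set $|d|=d_0$. We take $\beta_0$ much smaller than $d_0$ and $s_0$.

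\section{The return map: far from the secondary body}

Fix a large constant $Y$. Between two oppositions $y$ goes from $\pi/U$ to $-\pi/U$. Let $\Lambda_0$ be the passage from $y=Y$ to $y=-Y$, where each end point is represented by the label of the free orbit having the same $y$ and $w$. Thus $\Lambda_0$ is symplectic, and it is the identity for $\eps=0$.

\head{Proposition 2.} {\it There is a symplectic change of coordinates on $\Sigma$, composed of a rotation $w\mapsto e^{i\Theta_*(J)}w$ and of a map $O(U^2)$-close to the identity in $C^1$, after which the return map is
\begin{equation}\label{ret}
w\longmapsto e^{i\Phi(J(w'))}\,w',\qquad w'=S_{\eps,U}(w),\qquad S_{\eps,U}=\Lambda_+\circ\Lambda_0\circ\Lambda_- .
\end{equation}
Here
\begin{equation}\label{twist}
U\,\Phi'(J)=-{2\pi\over9p(J)^3}+O(U^{1/2}),
\end{equation}
and the maps $\Lambda_\pm$ are symplectic and equal to the identity for $\eps=0$. They are $O(U^\alpha)$-close in $C^1$, for some $\alpha\in(0,1/2]$, to maps corresponding to $U=0$, and the latter are $C^\infty$ in $(w,\eps)$.}

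\head{Proof of Proposition 2.} On the interval $Y\le y\le2\pi/U-Y$, taken modulo $2\pi/U$, put $\sigma(y)=2U^{-1}|\sin(Uy/2)|$. For $U=0$ we take $|y|\geq Y$ and $\sigma=|y|$. Let ${\cal S}_k$ be the class of functions $f$ which are smooth in $y$, analytic in the other variables on a fixed rotation invariant complex neighbourhood of their real domain, and satisfy $|\partial_y^jf|\le C_j\sigma^{-k-j}$ for all $j$, uniformly in $U$. We have
$$
|r|=\left|U^{-1}(e_1-{\rm Rot}_{-Uy}e_1)+U^{-1}(Q-e_1)\right| .
$$
The first vector has length $\sigma$, and its $j$-th derivative is $O(\sigma^{1-j})$ because $U\le2/\sigma$. The second one is bounded and independent of $y$. It follows that $-1/|r|+Uh_1$ is the sum of a function of $y$ in ${\cal S}_1$ and of an element of ${\cal S}_2$. Since $\partial_pK_0\ne0$, the equation $K=1/2$ is solved by
$$
p={\cal P}_0(J)+\eps{\cal P}_1(J,y)+\eps{\cal Q}_2(w,y,\eps),
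$$
with ${\cal P}_0=p(J)+O(U)$, ${\cal P}_1\in{\cal S}_1$ and ${\cal Q}_2\in{\cal S}_2$. With $y$ as time, $w$ follows the Hamilton equations of $-p$.

We now average over $\theta$, whose frequency $-{\cal P}_0'$ does not vanish. Suppose that the part of the Hamiltonian which depends on $\theta$ is $\eps{\cal Q}_k$, with ${\cal Q}_k\in{\cal S}_k$. The homological equation ${\cal P}_0'\,\partial_\theta\chi=\pm({\cal Q}_k-\av{{\cal Q}_k})$ has a solution $\chi\in{\cal S}_k$. The time-one map of $\eps\chi$, at frozen $y$, replaces ${\cal Q}_k$ by its average and adds terms of $\eps{\cal S}_{k+1}$. So, for every $k$, a symplectic map $\Psi_y$ with $\Psi_y-{\rm id}\in\eps{\cal S}_2$ reduces the expression of $p$ to
$$
{\cal P}_0+\eps{\cal P}_1+\eps\bar{\cal Q}+\eps{\cal Q}_k,\qquad\bar{\cal Q}\in{\cal S}_2,\quad\partial_\theta\bar{\cal Q}=0,\quad{\cal Q}_k\in{\cal S}_k .
$$
Extend ${\cal P}_1$ by zero for $|y|<Y$. For $|y|\le\pi/U$ put
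$$
{\cal T}_y(w)=e^{i\Theta(J,y)}w,\qquad\Theta(J,y)=\int_y^0\partial_J({\cal P}_0+\eps{\cal P}_1)\,dy',
$$
and write the solutions, for $|y|\ge Y$, as $w(y)=\Psi_y{\cal T}_y\,\hat w(y)$. Then $\hat w$ follows the Hamiltonian $-\eps(\bar{\cal Q}+{\cal Q}_k\circ{\cal T}_y)$. The derivatives of $\Theta$ in $(J,\eps)$ are $O(\sigma)$. Hence the $C^{k-2}$ norm of this Hamiltonian in $(w,\eps)$ is $O(\sigma^{-2})$, which is integrable in $y$ uniformly in $U$.

We take $\hat w(\pi/U)$ as the new coordinate on $\Sigma$, and define
$$
\Lambda_-:\hat w(\pi/U)\mapsto{\cal T}_Y^{-1}w(Y),\qquad\Lambda_+:{\cal T}_{-Y}^{-1}w(-Y)\mapsto\hat w(-\pi/U).
$$
Since $\Psi_{\pi/U}=\Psi_{-\pi/U}={\rm id}+O(U^2)$, we obtain (\ref{ret}) with $\Phi=\Theta(J,-\pi/U)-\Theta(J,\pi/U)$. Thus $U\Phi'=2\pi p''(J)+O(U\log(1/U))$, which gives (\ref{twist}).

For $U=0$ the same formulas define $\Lambda_\pm$, with
$$
\hat w(\pm\infty)=\lim_{y\to\pm\infty}{\cal T}_y^{-1}w(y).
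$$
These limits do not depend on $k$, so the maps are $C^\infty$. To compare $U>0$ with $U=0$, fix $k=6$. For $|y|\le Y_1$ all the above functions are analytic in $U$ on a disc of radius ${\rm const}/Y_1$. So they differ from their values at $U=0$ by $O(UY_1^{C})$, together with their derivatives of order at most three in $w$. The part $|y|\ge Y_1$ of either flow is $O(1/Y_1)$-close to the identity in $C^1$. It is enough to choose $Y_1=U^{-\alpha}$ with $\alpha$ small. \qed

\section{The return map: the close encounter}

We write $S_\eps=S_{\eps,0}$ for the scattering map of Hill's problem, and $Z=\partial_\eps S_\eps|_{\eps=0}$ outside ${\cal C}$. The first order term of a passage map is generated by the integral of the perturbation along the free orbit. Therefore $Z$ is the Hamiltonian vector field of $-W$ plus a function of $J$. In particular, for functions $F$ of $x$, and off the $\Gamma_j$,
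\begin{equation}\label{meanZ}
\av{ZF}=\bar ZF .
\end{equation}
On $\{\beta\ge\beta_0\}$ the free orbits stay away from $r=0$, so
\begin{equation}\label{far}
S_\eps={\rm id}+\eps Z+O(\eps^2)\quad\hbox{in every }C^k .
\end{equation}

Near ${\cal C}$ we use canonical charts of $T^*{\mathbb S}^2$. On a shell $\beta/2\le|b|\le2\beta$, where now $\beta\le\beta_0$ is a number, we denote by $O_*(\delta)$ a function whose $C^4$ norm in the variables $(b/\beta,\,v,\,\eps/\beta)$ is $O(\delta)$, uniformly in $\beta$.

\head{Proposition 3.} {\it If $\beta_0$ is small and $M$ is large, then $S_{\eps,U}$ is defined on $\{\beta\ge M\eps/4\}$, and the following holds there.

(i) There is a smooth vector field ${\bf c}(v)$ such that $(b',v')=S_\eps(b,v)$ satisfies, with $\tilde b=b+\eps\,{\bf c}(v)$,
\begin{equation}\label{ruth}
b'=b+\eps\,O_*(1),\qquad v'=\exp_v\left(-2\arctan\Big({\eps\over|\tilde b|}\Big){\tilde b\over|\tilde b|}\right)+O_*(\beta^{1/2}),
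\end{equation}
where $\exp$ is the exponential map of ${\mathbb S}^2$.

(ii) $\|S_\eps\|_{C^k}\le C\eps^{-k}$ for $k=1,2$, and $\|S_{\eps,U}-S_\eps\|_{C^1}\le CU^\alpha\eps^{-2}$ when $U^\alpha\ll\eps$.

(iii) If $U^\alpha\ll\eps$, the minimum of $|r|$ between the two oppositions is $\beta+O(\eps+\beta^2)$ when $\beta<\beta_0$, and is bounded below by a positive constant otherwise.}

\head{Proof of Proposition 3.} We first study the passage from $s=-s_0$ to $s=s_0$. Fix a real point $(b_0,v_0)$ with $|b_0|=\beta$, and put $s_\beta=|s|+\beta$. For real $s$ and a small constant $c_0$, consider the complex domain
$$
|b-b_0|\le c_0s_\beta,\quad|v-v_0|\le c_0,\quad|E-\tfrac12|\le c_0,\quad|\eps|\le c_0^2s_\beta,\quad|U|\le c_0 .
$$
By (\ref{box}), $r\cdot r=|b|^2/(2E)+2Es^2+O(s_\beta^3)$, where $|b|^2$ is extended analytically. So $1/|r|$ is analytic in this domain and is $O(1/s_\beta)$. By contraction, the equation $K=1/2$ has a solution $E={1\over2}+{\cal H}(b,v,s)$ with ${\cal H}=O(|\eps|/s_\beta)$. Up to the sign, ${\cal H}$ is the Hamiltonian of $(b,v)$ with $s$ as time. This choice of time removes the logarithmic delay of Coulomb scattering.

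The same construction for the Kepler Hamiltonian $|P|^2/2-\eps/|r|$ gives a function ${\cal H}_0$ of $|b|^2,s,\eps$. The two fixed point equations differ by $O(|\eps|)$, so
$$
{\cal H}={\cal H}_0+\eps{\cal R},\qquad{\cal R}=O(1).
$$
Cauchy estimates give $\partial_v{\cal R}=O(1)$, $\partial_b{\cal R}=O(1/s_\beta)$ and $\partial{\cal H}_0/\partial|b|^2=O(|\eps|/s_\beta^3)$. Hence, as long as $b=O(\beta)$,
\begin{equation}\label{field}
\left|{dv\over ds}\right|\le C|\eps|\left({\beta\over s_\beta^3}+{1\over s_\beta}\right),\qquad
\left|{db\over ds}\right|\le C|\eps|\left({\beta^2\over s_\beta^3}+1\right).
\end{equation}
Let $|\eps|\le16\beta/M$. Then $v$ changes by $O(|\eps|/\beta)$ and $b$ by $O(|\eps|)$. If $M$ is large, all the solutions starting in a fixed smaller polydisc of the variables $(b/\beta,v)$ stay in the domain. We divide the passage into three parts.

For $-s_0\le s\le-\sqrt\beta$, by (\ref{field}), $v$ changes by $O(\beta\log(1/\beta))$, and ${\cal H}_0$ contributes $O(\beta^2)$ to the change of $b$. By Cauchy estimates in $b,v,\eps$, we can replace $\partial_v{\cal R}$ by its value at $b=0$, $\eps=0$ and at the initial $v$, with an error $O(\beta/s_\beta+\beta\log(1/\beta))$. Therefore $b$ changes by $\eps{\bf c}_1(v)+O(\beta^{3/2})$. Here ${\bf c}_1$ is, up to the sign, the integral of the bounded function $\partial_v{\cal R}|_{b=0,\eps=0}$ over $(-s_0,0)$, and it does not depend on $\beta$.

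For $|s|\le\sqrt\beta$, in the variables $(b/\beta,v)$, the vector field of $\eps{\cal R}$ has integral $O(\sqrt\beta)$. The vector field of ${\cal H}_0$ has Lipschitz constant $O(|\eps|\beta/s_\beta^3)$, whose integral is $O(1/M)$. By Gronwall's lemma, the solution differs by $O(\sqrt\beta)$ from the Keplerian one. The Keplerian passage over this interval differs by $O(\beta)$ from the passage over the whole line. The latter is Rutherford scattering with unit speed and angular momentum $|b|$: it turns $v$ towards $-b$ by the angle $2\arctan(\eps/|b|)$.

For $\sqrt\beta\le s\le s_0$, $v$ changes again by $O(\beta\log(1/\beta))$.

These estimates hold on a fixed complex polydisc in $(b/\beta,v,\eps/\beta,U)$, so they can be differentiated. Thus the local passage satisfies (\ref{ruth}) with ${\bf c}_1$ in place of ${\bf c}$. It also differs from its value at $U=0$ by $O_*(U)$, in the components $(b/\beta,v)$.

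The map $S_{\eps,U}$ is the local passage preceded and followed by two regular maps. These consist of $\Lambda_\mp$ and of the passages between $y=\pm Y$ and $s=\mp s_0$, along which $|r|$ is bounded below by Proposition 1(iii). They are the identity for $\eps=0$. They are smooth in $(b,v,\eps)$ for $U=0$, and they change by $O(U^\alpha)$ in $C^1$ when $U>0$. For $U=0$ each of them has the form
$$
(b/\beta,\,v)\longmapsto\big(b/\beta+(\eps/\beta)\,{\bf c}_\pm(v),\,v\big)+O_*(\beta).
$$
The composition gives (i), with ${\bf c}={\bf c}_1+{\bf c}_-$. Returning to the unscaled variables, and using (\ref{far}) away from ${\cal C}$, we get (ii). Finally (iii) follows from (\ref{box}), since during the local passage $b$ changes by $O(\eps)$ and $E={1\over2}+O(\eps/\beta)$. \qed

Let $F$ be a smooth function of $w$, and let $F_0(v)$ be its restriction to ${\cal C}$. Then $F=F_0(v)+O_*(\beta)$. Taylor's formula in $\eps/\beta$, together with (\ref{far}), gives
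\begin{equation}\label{first}
F\circ S_\eps-F=\eps ZF+O(\eps^2/\beta^2),\qquad ZF=O(1/\beta).
\end{equation}
For $\beta<\beta_0$, one more order in (\ref{ruth}) gives
\begin{equation}\label{second}
F\circ S_\eps-F=\eps ZF+\eps^2Q_F+O\big(\eps^2\beta^{-3/2}+\eps^3\beta^{-3}\big),
\end{equation}
$$
Q_F={2\,{\rm Hess}F_0(b,b)\over|b|^4}-2\,({\bf c}\cdot\partial_b){\nabla F_0\cdot b\over|b|^2} .
$$

The twist in (\ref{ret}) is effective only where the exchange of $J$ depends on the phase. The next lemma shows that this is the case outside a small set.

\head{Lemma 2.} {\it If $\beta_0$ is small and $M$ is large, there is an integer $\nu\ge2$ such that, for small $\eps$ and all $\delta>0$,
$$
{\rm vol}\{\,V\in\Omega_2,\ \beta\ge M\eps/2,\ |\partial_\theta(J\circ S_\eps)|\le\delta\,\}\le C(\delta/\eps)^{1/\nu}.
$$}

\noindent
{\bf Proof of Lemma 2.} We may assume $\delta\le\eps$. On a shell of radius $\beta\le\beta_0$ we have $\partial_\theta=b_\theta\cdot\partial_b+O(\beta)\partial_b+O(1)\partial_v$. By (\ref{ruth}), in the $C^1$ norm of the scaled variables,
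$$
{\beta^2\over\eps}\,\partial_\theta(J\circ S_\eps)=-2\beta^2\,(b_\theta\cdot\partial_b){\nabla J_0\cdot b\over|b|^2}+O\Big(\beta^{1/2}+{\eps\over\beta}\Big),
$$
where $J_0=(1+3v_2^2)/2$. The vectors $b_\theta$ and $\nabla J_0$ are bounded away from zero. So the main term is $(\beta/|b|)^2\cos(2\phi-\phi_0)$ times a factor bounded away from zero, $\phi$ being the polar angle of $b$. Its zeros in $\phi$ are simple. For $\beta_0$ small and $M$ large, the shell therefore contributes a volume $O(\beta^2\cdot\beta^2\delta/\eps)$. The sum over dyadic shells is $O(\delta/\eps)$.

The same formula shows that $\partial_\theta ZJ=\pm\partial_\theta^2W$ is unbounded near ${\cal C}$. This function is analytic on $V^{-1}({\cal O})\setminus{\cal C}$, which is connected since ${\cal C}$ has codimension two, and it is not identically zero there. On $\{\beta\ge\beta_0\}$ we conclude by (\ref{far}) and by statement (a) of the Appendix. \qed

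From now on $\beta_0,M,\nu$ are fixed. We assume
\begin{equation}\label{window2}
\eps\to0,\qquad\eps\ge U^{\alpha_1},\qquad\alpha_1={\alpha\over12\nu} .
\end{equation}
This is (\ref{window}) with $\gamma={1\over3}-{1\over3+\alpha_1}$.

\section{The renewal of the phase}

We also keep track of the closest approach. Put $R=\eps\sqrt\ell$ and fix $\bar\rho>\varrho$. For functions $F(x,\rho)$, with $\rho\in[0,\bar\rho]$, define
\begin{equation}\label{defL}
{\cal L}F(x,\rho)=\av{1_{\{\beta\ge M\eps\}}\Big(F\big(x(S_\eps w),\min(\rho,\beta(w)/R)\big)-F(x,\rho)\Big)},
\end{equation}
where $w=(\theta,x)$. This would be the mean increment of $F$ in one conjunction if the phase were drawn at random, and the strongest deflections were ignored.

Let $w^{(n)}$ be the iterates of (\ref{ret}), and let $N\le C/(\eps^2\ell)$. Changing $f_0$ by a small amount in $L^1$ changes the law of the whole orbit by the same amount in total variation. So we may assume that $f_0$ is Lipschitz and compactly supported in $V^{-1}(\Omega)$.

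\head{Proposition 4.} {\it After a change of the initial density which is $o(1)$ in $L^1$, there are a filtration ${\cal F}_n$, a stopping time $n_*$, and an adapted process $(\xi_n,\rho_n)$, constant for $n\ge n_*$, with the following properties.

(i) For $n<n_*$ we have $V(\xi_n)\in\Omega_1$. With probability tending to one, either $n_*>N$ or $V(\xi_{n_*})\notin\Omega_1$, and for all $n\le\min(n_*,N)$
$$
\xi_n=x(w^{(n)})+O(U^{1/2}),\qquad\rho_n=\min\Big(\bar\rho,\ \min_{k<n}\beta(w^{(k)})/R\Big)+o(1).
$$

(ii) For all $n$ and $t\ge0$, $\ \PP(n<n_*,\ |d(\xi_n)|\le t)\le C(t+U^{1/2})$.

(iii) Let $F$ be bounded by $C$, with Lipschitz constant at most $C\eps^{-2}$, and put $F_n=F(\xi_n,\rho_n)$. Then
$$
\sum_{1\le n<N}\EE\,\Big|\,\EE[F_{n+1}-F_n\,|\,{\cal F}_n]-1_{\{n<n_*\}}\,{\cal L}F(\xi_n,\rho_n)\Big|\longrightarrow0 .
$$}

\noindent
{\bf Proof of Proposition 4.} Put $\eta=U^\alpha$, $\delta=U^{\alpha/2}$ and $\eta_1=U^{\alpha/2}\eps^{-2}$. By (\ref{window2}),
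\begin{equation}\label{small}
N^2\eta_1\to0,\qquad N\eta\,\eps^{-4}\to0,\qquad N(\delta/\eps)^{1/\nu}\to0 .
\end{equation}
A curve is {\it admissible} if it is a graph $x=x(\theta)$ with $|x'|\le U^{1/2}$. It is {\it full} if $\theta$ ranges over an interval of length $2\pi$. An {\it arc} is an admissible curve over an interval of length between $\eta$ and $2\eta$. An arc is {\it good} if at its midpoint $w_*$
$$
\beta(w_*)\ge M\eps,\qquad|\partial_\theta(J\circ S_\eps)(w_*)|\ge\delta .
$$

\head{The image of a good arc.} By Proposition 3(ii), the derivative of $J\circ S_{\eps,U}$ along a good arc equals
$$
\partial_\theta(J\circ S_\eps)(w_*)+O(U^\alpha\eps^{-2})=\partial_\theta(J\circ S_\eps)(w_*)\,(1+O(\eta_1)).
$$
The derivatives of all the components of $S_{\eps,U}$ are $O(1/\eps)$, so $J\circ S_{\eps,U}$ varies by $O(\eta/\eps)$ on the arc. By (\ref{ret}) and (\ref{twist}), the derivative of the new phase along the arc is then a constant times $1+O(\eta_1)$, and this constant has modulus at least $\delta/(CU)$. The image is therefore a graph of slope $O(U/(\delta\eps))\le U^{1/2}$, over an interval of length at least $\eta\delta/(CU)\ge U^{-1/4}/C$. We cut it into full admissible curves and a remainder. The remainder comes from a fraction $O(U^{1/4})$ of the arc.

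\head{The filtration.} In the coordinates of Proposition 2, the initial density is bounded, and uniformly Lipschitz along the circles $x={\rm const}$. We cut these circles into arcs and replace the density by its mean on each arc. This changes it by $O(\eta)$ in $L^1$. These arcs are the atoms of ${\cal F}_0$, with $\xi_0=x$ and $\rho_0=\bar\rho$.

For $n\ge1$, every surviving atom of ${\cal F}_n$ will be an interval which the $n$-th iterate maps onto a full admissible curve. We let $\xi_n$ be the value of $x$ at the left end of that curve. If $V(\xi_n)\notin\Omega_1$, we stop and put $n_*=n$. Otherwise we cut the curve into arcs. We discard the arcs which are not good, and the preimages of the remainders of the good ones. On the discarded set we put $n_*=n+1$ and $(\xi_{n+1},\rho_{n+1})=(\xi_n,\rho_n)$. The preimages of the new full curves are the surviving atoms of ${\cal F}_{n+1}$, and on them $\rho_{n+1}=\min(\rho_n,\beta(w_*)/R)$.

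At each step the density along the curves is distorted by a factor $1+O(\eta_1)$. So, for $1\le n\le N$, the conditional density of the phase of $w^{(n)}$ on a surviving atom of ${\cal F}_n$ is
\begin{equation}\label{unif}
{1\over2\pi}\,\big(1+O(N\eta_1)\big).
\end{equation}

\head{The estimates.} The iterates of the return map are injective and preserve the volume. Hence, for every Borel set ${\cal X}$,
\begin{equation}\label{liou}
\PP(n<n_*,\ w^{(n)}\in{\cal X})\le C\,{\rm vol}({\cal X}).
\end{equation}
This gives (ii). By Proposition 3(ii), every point of an arc which is not good belongs to
$$
{\cal B}=\{V\in\Omega_2\}\cap\Big(\{\beta\le2M\eps\}\cup\{\beta>2M\eps,\ |\partial_\theta(J\circ S_\eps)|\le2\delta\}\Big).
$$
By Lemma 2 and (\ref{small}),
$$
N\,{\rm vol}({\cal B})\le CN\eps^2+CN(\delta/\eps)^{1/\nu}=O(1/\ell)+o(1).
$$
The remainders have total probability $O(NU^{1/4})=o(1)$. So, by (\ref{liou}), the probability of being discarded or of visiting ${\cal B}$ before the step $N$ tends to zero. This proves (i).

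Finally, suppose that $w^{(n)}$, with phase $\theta$, is not discarded and is not in ${\cal B}$. Then $w=(\theta,\xi_n)$ has $\beta(w)\ge M\eps$, and
$$
(\xi_{n+1},\rho_{n+1})=\big(x(S_\eps w),\min(\rho_n,\beta(w)/R)\big)+O(\eta\,\eps^{-2}).
$$
By (\ref{unif}), the $n$-th term in (iii) is at most $C(\eta\eps^{-4}+N\eta_1)$, plus $C$ times the probability of being discarded or in ${\cal B}$ at the step $n$. The sum tends to zero by (\ref{small}). \qed

\section{The mean effect of the encounters}

We denote by ${\cal E}(\delta)$ any function of $(x,\rho)$ which is bounded by $C\eps^{-2}$, and also by a decreasing function of $|d|$ whose integral over $(0,d_0)$ is $O(\delta)$. By Proposition 4(ii),
\begin{equation}\label{occ}
\EE\left[1_{\{n<n_*\}}\,|{\cal E}(\delta)(\xi_n,\rho_n)|\right]\le C\delta+CU^{1/2}\eps^{-2}.
\end{equation}
Errors ${\cal E}(o(\eps^2\ell))$ are therefore negligible over $N$ steps. Put
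$$
{\sf e}=\eps\log\left(1+{\eps\over|d|}\right),\qquad\hbox{so that}\qquad{\eps^2\over|d|+\eps}\le{\sf e}\le{\eps^2\over|d|} .
$$
By Lemma 1, $\beta$ is comparable to $|d|+|z|$ near ${\cal C}$. Hence $\av{\beta^{-u}}\le C|d|^{1-u}$ for $u>1$, and
\begin{equation}\label{means}
\av{1_{\{\beta\ge M\eps\}}\,{\eps\over\beta}}\le C\eps\ell,\qquad
\av{1_{\{\beta\ge M\eps\}}\,{\eps^2\over\beta^2}}+\av{1_{\{\beta<M\eps\}}\,{\eps\over\beta}}\le C{\sf e}.
\end{equation}

\head{Lemma 3.} {\it Where $\beta\ge M\eps$, the increment of $d$ under $S_\eps$ is $O(\eps)$. For every piecewise smooth function $F(x)$ the increment is $O(\eps/\beta)$, and
$$
{\cal L}F=\eps\bar ZF+O({\sf e}).
$$}

\noindent
{\bf Proof of Lemma 3.} By (\ref{far}) and (\ref{ruth}), a Lipschitz function has increment $O(\eps/\beta)$. A smooth function of $x$ which vanishes on $\Gamma_j$ vanishes at $b=0$. So its increment near ${\cal C}$ is $O(|b'-b|+|b||v'-v|)=O(\eps)$. We apply this to the smooth extensions of $d$ from the two sides of $\Gamma_j$, which are comparable to $d$ and have the same sign. We obtain $|d\circ S_\eps-d|\le C\eps$.

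Let $\tilde F$ be a smooth extension of $F$ from the region containing $x$, and let $C_1$ be a large constant. If $|d|\ge C_1\eps$, the image stays in the same region, and $F$ and $\tilde F$ have the same increment. If $|d|<C_1\eps$, their increments differ by $O(\eps)$, which is $O({\sf e})$ in this range. By (\ref{first}),
$$
{\cal L}\tilde F=\eps\av{Z\tilde F}-\eps\av{1_{\{\beta<M\eps\}}Z\tilde F}+O\av{1_{\{\beta\ge M\eps\}}\,\eps^2\beta^{-2}} .
$$
We conclude by (\ref{meanZ}) and (\ref{means}). \qed

We now take $f\in C^\infty({\mathbb S}^2)$ and $g\in C^\infty[0,\bar\rho]$, and put
$$
g_\rho(u)=g(\min(u,\rho))-g(\rho).
$$
Let $\chi_0$ be a smooth cut-off function, equal to $1$ near $0$ and supported in $|d|\le d_0/2$. Define
$$
{\sf k}_1(d)={\chi_0(d)\over2\ell\sqrt{d^2+\eps^2}},\qquad
{\sf k}_2(d)={1\over2\pi R}\int_\RR g_\rho\left(\sqrt{u^2+d^2/R^2}\right)du .
$$
Then
\begin{equation}\label{masses}
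\int{\sf k}_1=1+O(1/\ell),\qquad\int{\sf k}_2=\int_0^\rho g_\rho(u)\,u\,du .
\end{equation}

\head{Lemma 4.} {\it For $F=f(V(x))\,g(\rho)$,
$$
{\cal L}F=\eps^2\ell\sum_{j=1}^4{1_{{\cal N}_j}\over c_j}\Big(g(\rho)\,\Delta f(V)\,{\sf k}_1(d)+f(V)\,{\sf k}_2(d)\Big)+{\cal E}(\eps^2\sqrt\ell).
$$}

\noindent
{\bf Proof of Lemma 4.} Consider first $F=f\circ V$, for which $\bar ZF=0$. In the layer $|d|<C_1\eps$, Lemma 3 gives ${\cal L}F=O({\sf e})$, and the integral of ${\sf e}$ over this layer is $O(\eps^2)$. Outside the ${\cal N}_j$ it gives ${\cal L}F=O(\eps^2)$.

Let now $C_1\eps\le|d|<d_0$. The whole circle satisfies $\beta\ge M\eps$, and we can apply (\ref{second}) to the smooth extension $\tilde F$. By Proposition 1(iii), the restriction of $\tilde F$ to ${\cal C}$ is $F_0(v)=f(|v_1|,v_2,|v_3|)$, so that $\Delta F_0=\Delta f(V)$. The first order term has mean zero. The error terms have mean $O(\eps^2|d|^{-1/2}+\eps^3d^{-2})$, which is ${\cal E}(\eps^2)$ on this range, and the part $\beta\ge\beta_0$ of the circle contributes $O(\eps^2)$.

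By Lemma 1 we can replace $b$ by $(d,z)$ in $Q_F$, and freeze $v$, with an error $O(1/\beta)$. We can also extend the integral in $z$ to $\RR$. Both changes contribute ${\cal E}(\eps^2)$. We have
$$
\int_\RR{d^2\,dz\over(d^2+z^2)^2}=\int_\RR{z^2\,dz\over(d^2+z^2)^2}={\pi\over2|d|},\qquad\int_\RR{z\,dz\over(d^2+z^2)^2}=0 .
$$
So the first term of $Q_F$ has integral $\pi\Delta f/|d|$. The second term is a combination of second derivatives of $\log|b|$. Since this function is harmonic, each of them is a derivative in $z$, and its integral vanishes. As $d\theta=dz/c_j$, the mean of $\eps^2Q_F$ is $\eps^2\Delta f/(2c_j|d|)$, up to ${\cal E}(\eps^2)$. On the range considered, this equals $\eps^2\ell\,\Delta f\,{\sf k}_1/c_j+{\cal E}(\eps^2)$.

For the product $f(V)g(\rho)$ there are two more terms. The first is $f(V)$ times the mean of $1_{\{\beta\ge M\eps\}}\,g_\rho(\beta/R)$. Removing the indicator costs ${\cal E}(\eps^2)$. The function $g_\rho$ is Lipschitz and vanishes for $u\ge\bar\rho$. By Lemma 1,
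$$
\av{g_\rho(\beta/R)}=R^2\,{\sf k}_2(d)/c_j+{\cal E}(R^3),
$$
and $R^2=\eps^2\ell$. The second term is the mean of the product of the increments of $f$ and $g$. It is at most $C\av{1_{\{M\eps\le\beta\le\bar\rho R\}}\,\eps/\beta}={\cal E}(\eps R)$. \qed

The kernels ${\sf k}_1,{\sf k}_2$ are concentrated at the orbit crossings. The next lemma allows us to replace them by their means over the secular cycle. Both are Lipschitz, are supported in $|d|\le d_0/2$, and satisfy
\begin{equation}\label{kstar}
|{\sf k}|+(|d|+\eps)\,|{\sf k}'|\le C\,{\sf k}_*,\qquad{\sf k}_*={1\over\ell\,(|d|+\eps)}+{R\over(|d|+R)^2} .
\end{equation}

\head{Lemma 5.} {\it Let ${\sf k}$ be one of ${\sf k}_1,{\sf k}_2$, let $\bar{\sf k}=\int{\sf k}$, and let $\psi(V,\rho)$ be smooth. For each $j$ there is a uniformly bounded function $\chi(x,\rho)$, with Lipschitz constant $O(1/\eps)$, such that
$$
{\cal L}\chi=\eps\,\psi\left(1_{{\cal N}_j}\,{\sf k}(d)-{\bar{\sf k}\over\omega_jT}\right)+{\cal E}(o(\eps)).
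$$}

\noindent
{\bf Proof of Lemma 5.} Let $\Xi(d)=\int_{-\infty}^d{\sf k}$, and let $\varphi\in(0,T)$ be the secular time since the last crossing of $\Gamma_j$. Put $\tilde\psi=\psi/\omega_j$ and
$$
\chi=\tilde\psi\,\Big(1_{{\cal N}_j}\big(\Xi(d)-\bar{\sf k}\,1_{\{d>0\}}\big)-\bar{\sf k}\,{\varphi\over T}\Big).
$$
The two jumps at $\Gamma_j$ cancel. Indeed, on ${\cal N}_j$,
$$
\chi=\tilde\psi\,\Xi(d)-\tilde\psi\,\bar{\sf k}\Big(1+{d\over\omega_jT}\Big).
$$
By (\ref{cj}), $\eps\bar Z\chi$ is the main term in the statement. So we must show that ${\cal L}\chi-\eps\bar Z\chi={\cal E}(o(\eps))$.

The variable $\rho$ changes only if $\beta\le\bar\rho R$, and $\chi$ is bounded. So we can freeze $\rho$ at the cost of ${\cal E}(R^2)$. Away from the support of ${\sf k}$ in ${\cal N}_j$, the function $\chi$ is piecewise smooth with bounded norms. The same is true for the second term in the last formula. For these, Lemma 3 gives an error $O({\sf e})$.

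It remains to treat $\tilde\psi\,\Xi(d)$ on ${\cal N}_j$. Denote increments by $[\,\cdot\,]$. Since $[d]=O(\eps)$, the function ${\sf k}_*$ changes by a bounded factor in one step, and (\ref{kstar}) gives
$$
[\tilde\psi\,\Xi]=\Xi\,[\tilde\psi]+\tilde\psi\,{\sf k}\,[d]+O\left(\eps\,{\sf k}_*\,\big|[\tilde\psi]\big|+{\eps^2\,{\sf k}_*\over|d|+\eps}\right).
$$
We apply Lemma 3 to $\tilde\psi$ and to $d$, and we use (\ref{means}). The result is
$$
{\cal L}(\tilde\psi\,\Xi)=\eps\,\psi\,{\sf k}+O\big({\sf e}+{\sf e}\,{\sf k}_*+\eps^2\ell\,{\sf k}_*\big).
$$
The error is a decreasing function of $|d|$. On $(0,d_0)$ we have
$$
\int{\sf e}=O(\eps^2\ell),\qquad\int{\sf k}_*=O(1),\qquad\int{\sf e}\,{\sf k}_*=O\left({\eps\over\ell}+{\eps\log\ell\over\sqrt\ell}\right).
$$
So the integral of the error is $o(\eps)$. \qed

By (\ref{cj}), (\ref{area}) and (\ref{defD}),
\begin{equation}\label{kappa}
\kappa:=\sum_{j=1}^4{1\over c_j\,\omega_jT}={4m^2\over V_1V_2\,T}={2\pi\over3V_2}\,{\cal D}(V).
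\end{equation}
We define
$$
{\cal G}F(v,\rho)=\kappa(v)\left(\Delta_vF(v,\rho)+\int_0^\rho\big(F(v,u)-F(v,\rho)\big)\,u\,du\right).
$$

\head{Proposition 5.} {\it For $F=f(V)g(\rho)$ there is a function $F_\eps=F+O(\eps\ell)$, with Lipschitz constant $O(\eps^{-2})$, such that
$$
{\cal L}F_\eps=\eps^2\ell\,{\cal G}F+{\cal E}(o(\eps^2\ell)).
$$}

\noindent
{\bf Proof of Proposition 5.} For each $j$ we apply Lemma 5 to ${\sf k}_1$ with $\psi=g\,\Delta f/c_j$, and to ${\sf k}_2$ with $\psi=f/c_j$. We subtract from $F$ the sum of these eight functions $\chi$, multiplied by $\eps\ell$. The statement follows from Lemma 4, (\ref{masses}) and (\ref{kappa}). \qed

\section{Proof of the theorems}

{\bf The limit in the number of conjunctions.} Extend $\kappa$ from $\overline\Omega_1$ to a smooth positive function on ${\mathbb S}^2$. Then ${\cal G}$ is a bounded jump perturbation of a smooth non-degenerate diffusion, so its martingale problem is well posed \cite[Section 4.10]{EK}. The solution $X=(V,\rho)$ is explicit. The first component is the diffusion with generator $\kappa\Delta$. Given its path, $\rho_s$ is the minimum of $\rho_0$ and of the marks $u$ of the points before time $s$ of a Poisson process with intensity $\kappa(V_s)\,ds\;u\,du$.

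Define $X^\eps_s=(V(\xi_n),\rho_n)$, with $n=1+\lfloor s/(\eps^2\ell)\rfloor$, until the step $n_*$ is reached. From then on, continue $X^\eps$ from its last position as a Markov process with generator ${\cal G}$, on an enlarged probability space. The first conjunction changes $V$ by $O(\eps/\beta)+o(1)$, and changes $\rho$ with probability $O(R^2)$. So the law of $X^\eps_0$ converges to $V_*(f_0\,dw)\otimes\delta_{\bar\rho}$.

Let $F=f(v)g(\rho)$. We apply Proposition 4(iii) to the function $F_\eps$ of Proposition 5. By (\ref{occ}), the errors in Proposition 5 have total expectation at most
$$
N\big(o(\eps^2\ell)+CU^{1/2}\eps^{-2}\big)=o(1).
$$
Since $F_\eps-F\to0$ uniformly, the process
$$
F(X^\eps_s)-\int_0^s{\cal G}F(X^\eps_{s'})\,ds'
$$
differs from a martingale by a process whose supremum on any bounded interval tends to zero in $L^1$. The linear combinations of such functions $F$ form a dense algebra. By statement (b) of the Appendix, $X^\eps$ converges in law to $X$.

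\head{Return to the orbit.} We use Proposition 4(i). With probability tending to one, the following holds until $V(\xi_n)$ leaves $\Omega_1$. By Proposition 2, $V(\xi_n)$ differs by $o(1)$ from the osculating value of $V$ at the $n$-th opposition. By Proposition 3(iii), $\rho_n$ differs by $o(1)$ from the minimum of $\bar\rho$ and of $|r|/R$ along the orbit up to that opposition. Note that
$$
{|r|\over R}={U^2\,|q-e_1|\over\mu\sqrt\ell} .
$$
For $|y|\ge Y$ we have $\dot y=-3p(J)+o(1)$, and $J$ varies by $O(\eps)$ on each of the two distant parts of the orbit. The passage through $|y|\le Y$ takes a bounded time. Hence the time between the oppositions $n$ and $n+1$ is
$$
{\pi\over3U}\left({1\over V_2(\xi_n)}+{1\over V_2(\xi_{n+1})}+o(1)\right).
$$
Since $U^5/(\mu^2\ell)=1/(U\eps^2\ell)$, the time $t$ of Theorem 1 is related to $s$ by
$$
t=\int_0^s{2\pi\over3V_2}\,ds'+o(1).
$$
The integrand is continuous and bounded above and below on $\overline\Omega_1$, so this time change is a continuous operation on the paths. By (\ref{kappa}), it replaces $\kappa$ with ${\cal D}$ in the generator.

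The limit $V$ has continuous paths and starts in $\Omega$. It is non-degenerate and $\partial\Omega$ is smooth, so it leaves $\overline\Omega$ immediately after reaching $\partial\Omega$. Thus the exit time from $\Omega$, and the path stopped at that time, are almost surely continuous functions of the path. This exit precedes the exit from $\Omega_1$. Theorem 1 follows. The Corollary follows too, because $\tau$ is finite almost surely and a time change does not alter the exit point.

Finally, the component $\rho$ almost surely does not jump at the time $\min(t,\tau)$, and its value there has no atom at $\varrho<\bar\rho$. Given the path of $V$, this value exceeds $\varrho$ with probability
$$
\exp\left(-\int_0^{\min(t,\tau)}{\cal D}(V_s)\,ds\int_0^\varrho u\,du\right).
$$
This proves Theorem 2. \qed

\section{Appendix: two classical tools}

{\bf (a) Sublevel sets.} {\it Let $F_0$ be real analytic and not identically zero on a connected open set, and let ${\cal K}$ be a compact subset. There are $\nu$ and $C$ such that every $F$ close enough to $F_0$ in the $C^\nu$ norm of a neighbourhood of ${\cal K}$ satisfies ${\rm vol}\{w\in{\cal K}:|F|\le\delta\}\le C\delta^{1/\nu}$ for all $\delta>0$.}

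Indeed, ${\cal K}$ is covered by finitely many balls, on each of which some directional derivative of $F_0$, of order $k\le\nu$, is bounded away from zero. The same then holds for $F$. If $k=0$, the sublevel set in that ball is empty for small $\delta$. If $k\geq1$, a function of one variable with $|F^{(k)}|\ge c$ is at most $\delta$ in modulus on a set of length $O((\delta/c)^{1/k})$, and Fubini's theorem gives the statement.

\head{(b) Approximate martingale problems.} {\it Let ${\cal G}$ map a dense subalgebra of $C({\cal K})$ into $C({\cal K})$, where ${\cal K}$ is a compact metric space, and let its martingale problem be well posed. Let $X^\eps$ be adapted c\`adl\`ag processes in ${\cal K}$ whose initial laws converge. Assume that for every $F$ in the subalgebra and every $s_1>0$ there are martingales ${\cal M}^\eps$ with
$$
\EE\sup_{s\le s_1}\left|F(X^\eps_s)-\int_0^s{\cal G}F(X^\eps_{s'})\,ds'-{\cal M}^\eps_s\right|\longrightarrow0 .
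$$
Then $X^\eps$ converges in law, in the Skorokhod space, to the solution of the martingale problem.}

Tightness follows from \cite[Theorems 3.9.1 and 3.9.4]{EK}, and the limit is identified by \cite[Theorem 4.8.10]{EK}.

\end{document}
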